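# Irreducibility and simple spectrum for preferential attachment models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the characteristic polynomial of the affine preferential attachment graph factors over the rationals. For every out-degree $m\ge2$ and every $\delta>-m$, with high probability, each eigenvalue either has bounded algebraic degree or is a Galois conjugate of the largest eigenvalue. The proportion of conjugates converges to the continuous spectral mass of the Pólya point tree, which is positive. When $m$ is a large constant, the characteristic polynomial is irreducible. The Barabási–Albert graph is then invertible, has simple spectrum, and is controllable from every single vertex.

The proof resamples a few edges that point to the oldest vertices, and computes the expected size of an eigenspace modulo a large prime. It uses the recent zero-free half-plane for Dedekind zeta functions.

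## 1. Introduction

### 1.1. Spectra of preferential attachment models

The model of Barabási and Albert [2] is the standard example of a sparse network with power-law degrees. Berger, Borgs, Chayes and Saberi [3] identified its local limit, the Pólya point tree. Garavaglia, Hazra, van der Hofstad and Ray [14] extended this to negative $\delta$, to random out-degrees and to several attachment rules.

Local convergence determines the limiting eigenvalue distribution, and it determines each multiplicity up to an error $o(n)$. It cannot decide whether the adjacency matrix is invertible, or whether two eigenvalues coincide. These exact questions matter in applications. For instance, the largest multiplicity equals the number of inputs needed to control linear dynamics on the network [27].

**Main results and innovation of this paper.** We show that, apart from eigenvalues of bounded algebraic degree, the spectrum is a single Galois orbit of simple eigenvalues. The local limit gives the size of this orbit.

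The main obstacle is that a row of the adjacency matrix has almost no randomness left once the other rows are known. A typical vertex has boundedly many edges. The neighbours of a hub can be read off from the missing out-edges of the other vertices. We therefore work with many hubs at once, and use only the random allocation of edges among them.

### 1.2. The model and its local limit

Fix an integer $m\ge2$ and $\delta>-m$. Start with vertices $1$ and $2$ joined by $m$ edges. Each vertex $v\ge3$ sends $m$ *out-edges* to $[v-1]$, one after another. Each of them chooses its target with probability proportional to the current degree plus $\delta$. This is the sequential model of [3], and model (D) of [14] with constant out-degree. The case $\delta=0$ is the Barabási–Albert model.

Let $G=G_n$ be the undirected multigraph on $[n]$. Let $A$ be its adjacency matrix, with edges counted with multiplicity. Put
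$$\Phi_n(t)=\det(t-A),\qquad \chi=\frac{m+\delta}{2m+\delta}\in(0,1).$$

By [3, 14], $G_n$ converges locally in probability to the Pólya point tree. Let $\mu$ be the expected spectral measure of this tree at its root. The empirical eigenvalue distribution of $A$ converges to $\mu$ in probability, and so does the mass that it gives to any fixed point [1]. We write
$$\mu_c=1-\sum_{\lambda}\mu(\{\lambda\})$$
for the mass of the continuous part. We abbreviate "with probability tending to one" by *whp*.

### 1.3. Main results and discussion

Let $F_n$ be the minimal polynomial over $\mathbb Q$ of the largest eigenvalue of $A$, and write $\Phi_n=F_nQ_n$. Since $G$ is connected, the Perron–Frobenius theorem shows that $F_n$ does not divide $Q_n$.

**Theorem 1.1 (A single giant Galois orbit).** *For all $m\ge2$ and $\delta>-m$ there is $D=D(m,\delta)$ such that, whp, every irreducible factor of $Q_n$ has degree at most $D$. Moreover,*
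$$\frac{\deg F_n}{n}\xrightarrow{\ \mathbb P\ }\mu_c>0 .$$

**Theorem 1.2 (Irreducibility).** *For every $\chi_0\in(0,\frac12)$ there is $m_0$ such that the following holds. If $m\ge m_0$ and $\chi\in[\chi_0,1-\chi_0]$, then $\Phi_n$ is irreducible over $\mathbb Q$ whp. In particular, this holds for every fixed $\delta$ and all sufficiently large fixed $m$.*

**Observations.**

1. Theorem 1.1 covers all power-law exponents $\tau=3+\delta/m>2$. It fails for $m=1$, where repeated pendant subtrees produce repeated eigenvalues of unbounded degree.

2. Theorem 1.2 needs some condition on $m\chi$. If $m\chi<1$, many vertices have vertex $1$ as their only neighbour, so $A$ is singular. Our value of $m_0$ is large, and we do not optimise it.

3. Both theorems rely on the following result, which enters only through Lemma 6.1. It comes from preprints of October 2026, and it would also follow from the extended Riemann hypothesis.

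**Theorem A (Cureton and Thorner [9]; Liu [21] obtains a larger half-plane).** *For every number field $\mathbb K$, the Dedekind zeta function $\zeta_{\mathbb K}(s)$ has no zero with $\operatorname{Re}s>31/32$.*

**Consequences of our main results.** The dimension of the span of $w,Aw,A^2w,\dots$ is the dimension of the space reachable by the control system $\dot x=Ax+u(t)w$. The pair $(A,w)$ is *controllable* if this dimension is $n$.

**Corollary 1.3 (Simple spectrum and controllability).**

*(a) Let $m\ge2$ and $\delta>-m$. Whp every repeated eigenvalue has algebraic degree at most $D$. Uniformly in $v\in[n]$, the space reachable from $w=e_v$ has dimension $(\mu_c+o_{\mathbb P}(1))n$.*

*(b) Under the assumptions of Theorem 1.2, whp $A$ is invertible and has simple spectrum. Whp the entries of every eigenvector are linearly independent over $\mathbb Q$, and $(A,w)$ is controllable for every nonzero $w\in\mathbb Q^n$.*

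**Idea of the proof.** Averaged over primes $p$, each irreducible factor has one root modulo $p$. It is therefore enough to show that a suitable $\lambda\in\mathbb F_p$ is an eigenvalue with probability at most $(1+o(1))/p$. There are three steps:

- **Spreading.** Solutions of the eigenvalue equation have linear support, unless $\lambda$ is an eigenvalue of a bounded subgraph.
- **Small corank.** After deleting the $k$ oldest vertices, the corank of $A-\lambda$ is a small fraction of $k$. We prove this from $k$ of order $n$ down to $k\approx(\log n)^2$, halving $k$ each time.
- **First moment.** Resampling edges among these $k$ hubs, the expected size of the kernel is at most $2+o(1)$.

The last step needs only *rank* information about the rest of the graph. We never have to understand the arithmetic of its resolvent, because summing over the values of a kernel vector on the hubs supplies the equidistribution modulo $p$.

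**Relation to the literature.** Spectra of preferential attachment graphs were studied numerically in [15], and for trees in [4]. For dense random matrices and graphs, simple spectrum is due to Tao and Vu [26] and controllability to O'Rourke and Touri [24]. Lopatto and Luh [22] reach polylogarithmic average degree. For bounded average degree, invertibility is known for random regular graphs [18, 20, 23] and for $k$-cores [13]. Bulk universality is known for random regular graphs [17], but it does not exclude a few repeated eigenvalues. We know of no earlier proof of invertibility, simple spectrum or irreducibility for preferential attachment graphs.

We borrow several ideas. Proving irreducibility by counting roots modulo primes is due to Breuillard and Varjú [6]. It was applied to dense matrices, under the extended Riemann hypothesis, by Eberhard [10] and by Ferber, Jain, Sah and Sawhney [12]. Decoupling of quadratic forms and corank reduction by exposing vertices come from [7, 8], and the use of high-degree vertices for the latter from [13]. Counting kernel vectors modulo $p$ is the approach of [18, 23]. Our count of structured vectors is in the spirit of [11, 16].

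**Open problems.** We do not determine the smallest admissible $m_0$, or the Galois group of $F_n$. It would also be interesting to treat the i.i.d. out-degrees of [14], and to prove simple spectrum without Theorem A.

**Structure of the rest of the article.** Section 2 recalls the Pólya urn description. Sections 3, 4 and 5 carry out the three steps above. Sections 6, 7 and 8 prove Theorem 1.1, Theorem 1.2 and Corollary 1.3.

## 2. Pólya urn description

Let $\psi_1=1$, and let $\psi_u\sim\mathrm{Beta}\big(m+\delta,\,(2u-3)m+(u-1)\delta\big)$ be independent for $u\ge2$. Define
$$W_t=\prod_{u=2}^t(1-\psi_u)^{-1},\qquad \pi_t(u)=\frac{\psi_uW_u}{W_t}\quad(u\le t).$$
Then $\pi_t$ is a probability measure on $[t]$, and $\pi_t([a])=W_a/W_t$ for $a\le t$.

**Theorem 2.1 (Pólya urn representation [3, 14]).** *The graph $G$ can be constructed so that, given $(\psi_u)$, all out-edges are independent and each out-edge of $v$ has its target distributed as $\pi_{v-1}$.*

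Put $\alpha=\chi/2$, $r=\min\{1,(m+\delta)/5\}$ and $\beta=1+1/r$.

**Lemma 2.2 (Regularity of the weights).** *Almost surely, $W_t/t^\chi$ converges to a limit in $(0,\infty)$. There are deterministic constants $C_q$ (for $q\ge -r$, $q\ne0$) and $C_0$ such that, almost surely for all large $t$,*
$$\sum_{u\le t}(u\psi_u)^q\le C_qt, \tag{2.1}$$
$$C_0^{-1}(|S|/t)^\beta\le\pi_t(S)\le C_0(|S|/t)^\alpha\qquad\text{for all }S\subseteq[t]. \tag{2.2}$$
*If $m+\delta\ge5$, then $\beta=2$ and we may take $C_0=6/\chi$.*

*Proof.* We have $\mathbb E\psi_u=\chi/u+O(u^{-2})$ and $\mathbb E\psi_u^2=O(u^{-2})$. Hence $\sum(\psi_u-\chi/u)$ and $\sum\psi_u^2$ converge almost surely, which proves the first claim.

Let $\Gamma$ be a Gamma variable with shape $m+\delta$. For $q\ge-r$, the variables $(u\psi_u)^q$ have bounded variances, and their means tend to $c_q=\mathbb E[(\Gamma/(2m+\delta))^q]$. By the strong law, their averages tend to $c_q$. This gives (2.1).

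Take $q=1/(1-\alpha)\le2$, so that $c_q\le1$. Summation by parts gives
$$t^{q-1}\sum_{u\le t}\pi_t(u)^q\longrightarrow\frac{c_q}{1-(1-\chi)q}\le\frac2\chi .$$
Hölder's inequality now gives the upper bound in (2.2).

For the lower bound, note that $\pi_t(u)\ge u\psi_u/(2t)$ for all $u\le t$ when $t$ is large. By Hölder's inequality and (2.1),
$$\sum_{u\in S}u\psi_u\ge|S|^{1+1/r}(C_{-r}t)^{-1/r}.$$
If $m+\delta\ge5$, we may take $C_{-1}=2/\chi$. ∎

From now on we condition on a sequence $(\psi_u)$ satisfying Lemma 2.2, and take $n$ large. Statements that hold whp under this conditioning also hold whp without it, by bounded convergence. Unless stated otherwise, $c$ and $C$ denote positive constants that do not depend on $n$ or on $(\psi_u)$.

## 3. Blocks and unique neighbours

### 3.1. Parameters and blocks

Set
$$\varepsilon=\frac{\chi(1-\chi)}{80\beta},\qquad K=\Big\lceil\frac1{(m-1)\varepsilon}\Big\rceil,\qquad P=n^{K+200},\qquad \varepsilon_0=\frac{\varepsilon}{50(K+200)} .$$
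For $1\le s\le n$, write $s^+=s(n/s)^\varepsilon$. This is increasing in $s$ and at least $n^\varepsilon$.

Four further constants are chosen in the following order:

- a small $\theta$, in Lemmas 3.1 and 3.2;
- a small $\gamma$, in Lemma 4.1;
- a large $b$, in Proposition 4.2;
- a small $\zeta$, depending on all the others.

Let $k_i=2^i\lceil(\log n)^2\rceil$, and let $h$ be the largest index with $k_h\le\zeta n$.

To form a *block with parameters $(k,\nu)$*, take a deterministic interval of $\lceil2\nu(n/k)^\chi\rceil$ vertices, and keep those whose first out-edge ends in $[k]$. We use the following blocks:

- $N_1$, with parameters $(k_0,n^{\varepsilon/4})$;
- $N_2$, with parameters $(k_0,n^{\varepsilon/2})$;
- $B_i$, with parameters $(k_i,bk_i)$, for $0\le i<h$.

The total length of the intervals is at most $Cb\zeta^{1-\chi}n+o(n)$. For small $\zeta$ we can therefore place them disjointly among the last $\theta n/2$ vertices. By Chernoff's bound, whp every block has size between $\nu$ and $5\nu$. We assume this from now on.

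For $0\le i<h$, let
$$X_i=[k_{i+1}]\cup N_1\cup N_2\cup B_0\cup\dots\cup B_i ,$$
and let $\mathcal G_i$ be the $\sigma$-field generated by the blocks in this union. Put $s_0=1$ and $s_i=\varepsilon_0k_i/2$ for $i\ge1$. Since $|X_i|\le(10b+2)k_i+10n^{\varepsilon/2}$, for small $\zeta$ we have
$$|X_i|\le\theta n,\qquad |X_i|\le s^+\quad\text{for all }s\ge s_i. \tag{3.1}$$

Given $\mathcal G_i$, the out-edges remain independent, and only first out-edges are affected by the conditioning. The first out-edge of a vertex $v\notin X_i$ has conditional law at most $2\pi_{v-1}$.

### 3.2. Small sets have unique neighbours

**Lemma 3.1 (Unique neighbours).** *If $\theta$ is small, then whp the following holds for all $i<h$. Let $s_i\le|S|\le\theta n$, and suppose that every component of $G[S]$ meets $X_i$ or has at least $K$ vertices. Then some vertex outside $S\cup X_i$ is joined to $S$ by exactly one edge.*

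*Proof.* Fix $i$ and condition on $\mathcal G_i$. Write $X=X_i$, $s=|S|$ and $\sigma=s/n\le\theta$. Call $S$ *heavy* if $\pi_n(S)>\sigma^{1-\varepsilon}$, and *light* otherwise. The constants in this proof depend only on $m$ and $\delta$.

We will twice use the following union bound. For small $\theta$, the quantity $\log\binom ns\le s\log(e/\sigma)$ is at most an arbitrarily small multiple of $s^+$. So an event of probability $e^{-cs^+}$ can be excluded for all $S$ simultaneously, with error $e^{-c'n^\varepsilon}$.

*Heavy sets.* By (2.1) with $q=2/\varepsilon$ and Hölder's inequality, $\pi_n(S\setminus[n/2])\le C\sigma^{1-\varepsilon/2}$. For heavy $S$ and $v\in(n/2,3n/4]$, this and (2.2) give
$$\tfrac12\sigma^{1-\varepsilon}\le\pi_{v-1}(S)\le\tfrac12 .$$
Each such $v$ sends exactly one edge to $S$ with probability at least $2^{-m}\sigma^{1-\varepsilon}$, independently. Except with probability $e^{-cs^+}$, at least $cs^+>(m+1)s$ of them do so. At most $(m+1)s$ vertices lie in $S$ or receive an edge from $S$, and this interval is disjoint from $X$. The conclusion follows for all heavy sets.

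*Two properties of light sets.* The expected number of edges entering a light set $S$ from outside is at most
$$|X|+2m\,\pi_n(S)\sum_{v\le n}W_n/W_v\le Cs^+ .$$
By Chernoff's bound and the union bound, we may assume that every light $S$ receives at most $C's^+$ such edges.

Next, let $\eta=(1-\chi)/(2\beta)$ and $a=\lceil s\sigma^{-\eta}\rceil$. If $|S\cap[a]|\ge s/100$, then (2.2) gives
$$\pi_n(S)\ge\pi_n([a])\,\pi_a(S\cap[a])\ge c\,\sigma^{\chi+\eta\beta}>\sigma^{1-\varepsilon}.$$
So a light set has at least $0.99s$ vertices outside $[a]$.

*Counting forests.* If $S$ satisfies the assumption on components, then $G[S]$ has a rooted spanning forest $F$ in which every vertex of $S\cap X$ is a root and there are at most $s/K$ other roots. For such a pair $(S,F)$, let $\mathcal A(S,F)$ be the event that $F\subseteq G$ and that at most $C's^+$ edges enter $S$ from outside.

In any one graph, the number of pairs with $|S|=s$ for which $\mathcal A(S,F)$ occurs is at most
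$$(e\sigma^{-\varepsilon})^s\,(eK/\sigma)^{s/K}\,(C\sigma^{-\varepsilon})^s. \tag{3.2}$$
The first two factors count the roots inside $X$, using (3.1), and the roots outside $X$. For the third factor, explore $F$ from its roots. We inspect at most $Cs^+$ edge ends and accept at most $s$ of them.

*Repeats.* Fix a pair $(S,F)$ with $S$ light. Call an out-edge of a vertex in $S\setminus[a]$ *free* if it is not in $F$ and is not the first out-edge of a vertex in $X$. Since $F$ has at most $s-|S\cap X|$ edges, the number of free edges is at least
$$(0.99m-1)s\ge0.98(m-1)s .$$

Reveal all the other edges. This decides $\mathcal A(S,F)$, and we suppose that it occurs. Now reveal the free edges one at a time. Call a free edge a *repeat* if its target lies in $S\cup X$, or is already joined to $S$ by a revealed edge. There are at most $Cs^+$ such targets. By (2.2), each free edge is a repeat with conditional probability at most
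$$C(s^+/a)^\alpha\le C\sigma^{\alpha\eta/2}=C\sigma^{10\varepsilon}.$$

Suppose that the conclusion of the lemma fails for $S$. Then the target of each free edge that is not a repeat must be hit by a later free edge. So at least half of the free edges are repeats. This has probability at most $2^{ms}(C\sigma^{10\varepsilon})^{0.49(m-1)s}$.

Multiply this bound by (3.2), and use $1/K\le(m-1)\varepsilon$. The probability that some light set of size $s$ fails is at most $(C\sigma^\varepsilon)^s$. If $C\theta^\varepsilon\le\frac12$, the sum over $s\le\theta n$ is $O(n^{-\varepsilon/2})$. This allows a union bound over the $O(\log n)$ values of $i$. ∎

### 3.3. Solutions are spread out

In Sections 3–6, $p$ is a prime in $[P,2P]$ and $\lambda\in\mathbb F_p$. For $U\subseteq[n]$, let $\operatorname{cork}(U)$ be the corank over $\mathbb F_p$ of $A-\lambda$ with the rows and columns in $U$ deleted. Deleting one more vertex changes it by at most one.

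Let $\mathcal S_i$ be the family of unions of any of the blocks $N_2,B_0,\dots,B_{i-1}$, including the empty union. Call $(p,\lambda)$ *admissible* if

- **(A1)** $\lambda$ is not an eigenvalue modulo $p$ of any induced subgraph with fewer than $K$ vertices;
- **(A2)** $\operatorname{cork}([k_h]\cup U)\le\varepsilon_0k_h$ for all $U\in\mathcal S_h$.

Call $y\in\mathbb F_p^n$ *spread* if, for every $c\in\mathbb F_p$, at least $\theta n$ of its entries differ from $c$.

**Lemma 3.2 (Spreading).** *If $\theta$ is small, the following event $\Omega$ holds whp. For all admissible $(p,\lambda)$ and all $i<h$, every $y\in\mathbb F_p^n$ with $|\operatorname{supp}y|\ge s_i$ and $(A-\lambda)y=0$ outside $X_i$ is spread.*

*Proof.* Let $S=\operatorname{supp}y$. On a component of $G[S]$ that misses $X_i$, the vector $y$ restricts to an eigenvector. By (A1), such a component has at least $K$ vertices. The equation fails at any vertex outside $S$ that is joined to $S$ by exactly one edge. Lemma 3.1 therefore gives $|S|>\theta n$, which is the case $c=0$.

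Let $c\ne0$, and suppose that $U=\{u:y_u\ne c\}\cup X_i$ has at most $2\theta n$ vertices. Every vertex outside $U$ and not adjacent to $U$ has degree congruent to $\lambda$ modulo $p$. As $p>2mn$, all these vertices have the same degree.

Fix $\eta>0$. By local convergence there is $\Delta$ such that, whp, at most $\eta n$ vertices have a neighbour of degree above $\Delta$. Then at most $\eta n+2\theta(\Delta+1)n$ vertices lie in $U$ or are adjacent to it. For small $\eta$ and $\theta$ this is a contradiction, since degrees $m$ and $m+1$ both have positive limiting frequency. ∎

## 4. The corank after deleting the oldest vertices

We first show that solutions cannot avoid a block, although blocks contain only a small proportion of the vertices.

**Lemma 4.1 (Solutions do not vanish on blocks).** *Let $\gamma$ be small, and fix $(p,\lambda)$ and $i<h$. Let $B$ be one of the blocks in $X_i$, and let $Z,Z'$ be disjoint $\mathcal G_i$-measurable subsets of $X_i\setminus B$. Outside an event of conditional probability at most $e^{-\gamma|B|}$, the following holds.*

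*Suppose that $\Omega$ occurs, that $(p,\lambda)$ is admissible, and that*
$$\operatorname{cork}(Z\cup Z'\cup B)+|Z'|\le\gamma|B| .$$
*Then every $y$ with $y|_Z=0$, with $(A-\lambda)y=0$ outside $Z\cup Z'$, and with $|\operatorname{supp}y|\ge s_i$ has more than $\gamma|B|$ nonzero entries in $B$.*

*Proof.* Condition on $\mathcal G_i$, and fix $T\subseteq B$ with $|T|=\lfloor\gamma|B|\rfloor$. Reveal all edges except the second out-edges of the vertices in $B\setminus T$. This determines the space
$$Y=\{y:\ y=0\text{ on }Z\cup(B\setminus T),\quad (A-\lambda)y=0\text{ outside }Z\cup Z'\cup B\}.$$
Indeed, the unrevealed edges start at vertices where $y$ vanishes and where no equation is imposed.

Under the hypotheses, $\dim Y\le2\gamma|B|$, and every $y\in Y$ with $|\operatorname{supp}y|\ge s_i$ is spread. Both are properties of the revealed edges, and we assume that they hold.

Now reveal the remaining edges one at a time. When the edge from $v$ is revealed, impose the equation at $v$. On $Y$ this equation reads $y_u+f_v(y)=0$, where $u\sim\pi_{v-1}$ is the new target and $f_v$ is a known linear functional.

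Suppose that the current subspace contains a vector $y$ with $|\operatorname{supp}y|\ge s_i$. Then $y$ is spread. Since $v>n-\theta n/2$, at least $\theta n/2$ vertices $u<v$ have $y_u\ne-f_v(y)$. By (2.2), the dimension drops with probability at least $\theta_1=C_0^{-1}(\theta/2)^\beta$.

The dimension can drop at most $2\gamma|B|$ times. If $\gamma\le\theta_1/8$, Chernoff's bound shows that such a vector survives all the equations with probability at most $e^{-\theta_1|B|/16}$. There are at most $\exp(\gamma|B|\log(e/\gamma))$ choices of $T$. A union bound finishes the proof when $\gamma$ is small. ∎

Write $\mathrm e(x)=\exp(2\pi\mathrm ix/p)$. We need the following standard Littlewood–Offord bound. Let $I_1,\dots,I_N$ be independent Bernoulli variables with mean $\psi\le\frac12$, and let $y_1,\dots,y_N\in\mathbb F_p$ be nonzero. Fourier inversion and Hölder's inequality give
$$\max_c\mathbb P\Big(\sum_vI_vy_v=c\Big)\le\frac1p\sum_{t\in\mathbb F_p}|1-\psi+\psi\,\mathrm e(t)|^N\le\frac1p+\frac C{\sqrt{N\psi}} . \tag{4.1}$$

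**Proposition 4.2 (Small corank).** *Let $b$ be large. Whp, for all admissible $(p,\lambda)$:*

*(a) $\operatorname{cork}([k_i]\cup U)\le\varepsilon_0k_i$ for all $0\le i\le h$ and $U\in\mathcal S_i$;*

*(b) every nonzero $y$ with $(A-\lambda)y=0$ outside $[k_0]\cup N_1$ has more than $\gamma|N_2|$ nonzero entries in $N_2$.*

*Proof.* We exclude polynomially many events, each of probability at most $e^{-ck_0}$. So we may fix $(p,\lambda)$, $i$ and $U$, and we work on $\Omega$.

We prove (a) by downward induction on $i$. The case $i=h$ is (A2). Suppose that (a) holds for $i+1$, fix $U\in\mathcal S_i$, and write $k=k_i$. Let $\kappa_j=\operatorname{cork}([j]\cup U)$, so that $\kappa_{2k}\le2\varepsilon_0k$.

Condition on the blocks that make up $U$, and restore the vertices $j=2k,2k-1,\dots,k+1$ in this order. Before step $j$, reveal the targets of all edges that end outside $[j]$. This determines the kernel $Y_j$ of the matrix with $[j]\cup U$ deleted.

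Call step $j$ *open* if some $y\in Y_j$ is nonzero at $\gamma bk$ or more vertices $v$ that lie in the interval of $B_i$ and whose first out-edge ends in $[j]$. This depends only on the revealed information.

*Most open steps reduce the corank.* At an open step, the first out-edges of these vertices end at $j$ independently, each with probability $\pi_j(j)=\psi_j$. If the row of $j$ is not orthogonal to $y$, then symmetry of the matrix gives $\kappa_{j-1}=\kappa_j-1$.

By (2.1), there is $c_1>0$ such that $c_1/k\le\psi_j\le\frac12$ for all but $\varepsilon_0k/8$ of the steps. At the remaining open steps, (4.1) shows that the corank fails to drop with conditional probability at most $1/p+C(\gamma bc_1)^{-1/2}$. For large $b$, this is at most $\varepsilon_0/16$. So, except with probability $e^{-ck}$, the corank fails to drop at no more than $\varepsilon_0k/4$ open steps.

*Every step with $\kappa_j\ge\varepsilon_0k/2$ is open.* Since $p>n$, some $y\in Y_j$ is nonzero on the joint support of $Y_j$. This vector satisfies $|\operatorname{supp}y|\ge\kappa_j\ge s_i$. The induction hypothesis applies to $U\cup B_i\in\mathcal S_{i+1}$, and gives
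$$\operatorname{cork}([j]\cup U\cup B_i)\le2\varepsilon_0k+k\le\gamma|B_i|$$
when $b\ge2/\gamma$. Apply Lemma 4.1 with $B=B_i$, $Z=[j]\cup U$ and $Z'=\varnothing$. It shows that $y$ has more than $\gamma bk$ nonzero entries in $B_i$. The first out-edges of these vertices end in $[k]\subseteq[j]$, so the step is open.

*Conclusion of (a).* If $\kappa_j\ge\varepsilon_0k/2$ at all $k$ steps, then $\kappa_k\le2\varepsilon_0k-k+\varepsilon_0k/2<0$, which is impossible. After the last step with $\kappa_j<\varepsilon_0k/2$, the corank increases by at most $1+\varepsilon_0k/4$. Hence $\kappa_k\le\varepsilon_0k$.

For (b), apply Lemma 4.1 with $i=0$, $B=N_2$, $Z=\varnothing$ and $Z'=[k_0]\cup N_1$. By (a) with $U=N_2$, the quantity in its hypothesis is at most $2k_0+2|N_1|=o(|N_2|)$. ∎

## 5. The expected size of the kernel

In this section, write $k=k_0$ and $N=N_1\cup N_2$. For $v\in N$, let $\ell(v)\in[k]$ be the target of the first out-edge of $v$. We call it the *label* of $v$. Let $\mathcal F$ be generated by $N_1$, $N_2$ and all the other edges. Given $\mathcal F$, the labels are i.i.d. with law $\pi_k$.

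Let $\mathcal V\subseteq\mathbb F_p^n$ be the space of vectors that are constant on $[k]$. The symmetric bilinear form
$$M(y',y)=y'^{\mathsf T}(A-\lambda)y,\qquad y,y'\in\mathcal V,$$
does not depend on the labels. We also regard $M$ as a map from $\mathcal V$ to its dual, and write $\kappa=\dim\ker M$. A vector $c\in\mathbb F_p^{N}$ is identified with the functional $y\mapsto\sum_vc_vy_v$.

Let $\mathcal E(p,\lambda)\in\mathcal F$ be the event that $N_1$ and $N_2$ have the sizes stated in Section 3.1, and that

- **(E1)** $\kappa\le\varepsilon_0k+1$;
- **(E2)** every nonzero $y\in\mathcal V$ with $My\in\mathbb F_p^{N_1}$ has more than $\gamma|N_2|$ nonzero entries in $N_2$.

By Proposition 4.2, whp $\mathcal E(p,\lambda)$ occurs for all admissible pairs.

**Proposition 5.1 (First moment).** *Uniformly in $(p,\lambda)$, on $\mathcal E(p,\lambda)$,*
$$\mathbb E\big[\,|\ker(A-\lambda)|\ \big|\ \mathcal F\big]\le2+o(1).$$
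*Consequently, $\mathbb P\big(\det(A-\lambda)=0\text{ in }\mathbb F_p,\ \mathcal E(p,\lambda)\big)\le(1+o(1))/p$.*

*Proof.* The consequence holds because a nontrivial kernel has at least $p$ elements. All expectations below are over the labels.

Put $L=\lfloor n^{\varepsilon/20}\rfloor$ and $J=L^3$. By (E1) and the choice of $\varepsilon_0$,
$$p^\kappa\le pL^{k/2}. \tag{5.1}$$
Let $\|\cdot\|$ denote the distance to the nearest integer, and let $\ell\sim\pi_k$. Suppose that $f:[k]\to\mathbb F_p$ has $f(1)=0$, and that $\|f(u)/p\|>1/(100L)$ for some $u$. Every label has probability at least $ck^{-\beta}$, so $|\mathbb E\,\mathrm e(f(\ell))|^2\le1-ck^{-2\beta}L^{-2}$. Hence
$$|\mathbb E\,\mathrm e(f(\ell))|^J\le p^{-k}. \tag{5.2}$$

**Step 1: Fourier expansion.** Every vector in $\mathbb F_p^n$ is uniquely $y+x$, where $y\in\mathcal V$ and $x$ is supported on $[k]\setminus\{1\}$. The letters $x$ and $\xi$ always denote vectors of the latter kind. Orthogonality of characters gives
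$$|\ker(A-\lambda)|=p^{1-k}\sum_{x,\xi}T(x,\xi),$$
where
$$T(x,\xi)=\frac1{|\mathcal V|}\sum_{y,y'\in\mathcal V}\mathrm e\big((y'+\xi)^{\mathsf T}(A-\lambda)(y+x)\big).$$
The terms with $x=0$ contribute $|\mathcal V\cap\ker(A-\lambda)|$. By symmetry, so do the terms with $\xi=0$. Since $T(0,0)=p^\kappa>0$,
$$|\ker(A-\lambda)|\le2\,|\mathcal V\cap\ker(A-\lambda)|+p^{1-k}\sum_{x\ne0,\ \xi\ne0}T(x,\xi). \tag{5.3}$$

**Step 2: The first term.** We have $\mathcal V\cap\ker(A-\lambda)\subseteq\ker M$. Fix a nonzero $y\in\ker M$. By (E2), it has at least $J$ nonzero entries in $N_2$. Also, $\xi^{\mathsf T}(A-\lambda)y$ equals $\sum_{v\in N}y_v\xi_{\ell(v)}$ plus a term that does not depend on the labels. By Fourier inversion, Hölder's inequality and (5.2),
$$\mathbb P\big((A-\lambda)y=0\big)\le p^{1-k}\sum_\xi|\mathbb E\,\mathrm e(\xi_\ell)|^J\le L^{1-k}+p^{-k}.$$
Together with (5.1), this gives $\mathbb E|\mathcal V\cap\ker(A-\lambda)|\le1+o(1)$.

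**Step 3: A quadratic phase.** Choose a symmetric generalised inverse $R$ of $M$, so that $MRM=M$. Let $a_x$ be the functional $y\mapsto y^{\mathsf T}(A-\lambda)x$ on $\mathcal V$. It equals $y\mapsto\sum_{v\in N}x_{\ell(v)}y_v$ plus a functional that does not depend on the labels. Summing over $y'$ and then over $y$ gives
$$T(x,\xi)=p^\kappa\,\mathbf 1\{a_x,a_\xi\in\operatorname{im}M\}\;\mathrm e\big(\xi^{\mathsf T}(A-\lambda)x-a_\xi(Ra_x)\big).$$
The indicator is the average of $\mathrm e(a_x(y)+a_\xi(y'))$ over $y,y'\in\ker M$.

Put $z_u=(x_u,\xi_u)\in\mathbb F_p^2$ for $u\in[k]$, so that $z_1=0$. Equip $\mathbb F_p^2$ with the symmetric form $\langle(s,t),(s',t')\rangle=st'+ts'$. Then $|\mathbb E\,T(x,\xi)|\le p^\kappa\Theta(z)$, where
$$\Theta(z)=\max_{g_1,g_2}\Big|\mathbb E\,\mathrm e\Big(g_1+g_2-\sum_{v\in N_1,\,w\in N_2}R_{vw}\langle z_{\ell(v)},z_{\ell(w)}\rangle\Big)\Big| .$$
Here $g_j$ ranges over all $\mathbb F_p$-valued functions of the labels in $N_j$.

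**Step 4: Many invertible submatrices.** Call $c\in\mathbb F_p^{N_1}$ *poor* if $Rc$ has fewer than $\gamma|N_2|/(\kappa+1)$ nonzero entries in $N_2$. Any $\kappa+1$ poor vectors are linearly dependent. Otherwise their span would contain a nonzero $c\in\operatorname{im}M$, and $y=Rc$ would violate (E2).

So the poor vectors span a space of dimension at most $\kappa$. After discarding at most $\kappa$ vertices of $N_1$, no nonzero vector supported on the remaining vertices is poor. Among the remaining vertices, choose disjoint sets $V_1,\dots,V_J$ of size $L$. This is possible because $JL\le n^{\varepsilon/5}$.

Each matrix $R_{V_i,N_2}$ keeps rank $L$ when any $JL$ of its columns are deleted. Hence, for each $i$, the set $N_2$ contains $J$ disjoint $L$-element sets $U$ for which $R_{V_i,U}$ is invertible.

**Step 5: Decoupling.** Let $x\ne0$ and $\xi\ne0$. Let $\mathcal Z$ be the span of the $z_u$, and let $d\in\{1,2\}$ be its dimension. The space $\mathcal Z$ is not a coordinate axis and $p$ is odd, so $\langle\cdot,\cdot\rangle$ is nondegenerate on $\mathcal Z$. For $t\in\mathcal Z$, put
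$$\varphi(t)=|\mathbb E\,\mathrm e(\langle z_\ell,t\rangle)|,\qquad\Lambda=\sum_{t\in\mathcal Z}\varphi(t)^J .$$
We claim that
$$\Theta(z)\le(\Lambda/p^{d/2})^L. \tag{5.4}$$

Let $\ell'$ be an independent copy of the labels, and put
$$Y_v=\sum_{w\in N_2}R_{vw}(z_{\ell(w)}-z_{\ell'(w)})\in\mathcal Z .$$
The Cauchy–Schwarz inequality, followed by Hölder's inequality over $V_1,\dots,V_J$, gives
$$\Theta(z)^2\le\mathbb E\prod_{v\in N_1}\varphi(Y_v)\le\max_i\mathbb E\prod_{v\in V_i}\varphi(Y_v)^J\le\Lambda^L\max_i\max_{u\in\mathcal Z^{V_i}}\mathbb P\big((Y_v)_{v\in V_i}=u\big).$$
By Fourier inversion on $\mathcal Z^{V_i}$, the last probability is at most
$$p^{-dL}\sum_{t\in\mathcal Z^{V_i}}\ \prod_{w\in N_2}\varphi\Big(\sum_{v\in V_i}R_{vw}t_v\Big).$$
Keep only the factors from the $J$ sets $U$ of Step 4, and apply Hölder's inequality over these sets. Each $R_{V_i,U}$ is invertible, so the sum is at most $\Lambda^L$. This proves (5.4).

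For $\rho>0$, define the Bohr set
$$\mathcal B_\rho(z)=\{t\in\mathcal Z:\ \|\langle z_u,t\rangle/p\|\le\rho\text{ for all }u\in[k]\},$$
and write $\mathcal B=\mathcal B_{1/(100L)}(z)$. By (5.2), $\Lambda\le|\mathcal B|+1$. If $|\mathcal B|\le p^{d/2}/4$, then (5.4) gives $\Theta(z)\le2^{-L}\le p^{-4k}$. There are fewer than $p^{2k}$ vectors $z$, so these terms contribute $o(1)$ to the expectation of (5.3).

**Step 6: Counting the remaining $z$.** Suppose that $|\mathcal B|>p^{d/2}/4$. The $L$-fold sumset of $\mathcal B$ contains $0$ and lies in $\mathcal B_{1/100}(z)$. The latter set contains no nontrivial subgroup: if it contains all multiples of $t$, then $\langle z_u,t\rangle=0$ for all $u$, and so $t=0$. The sumset therefore has trivial stabiliser, and Kneser's theorem gives
$$|\mathcal B_{1/100}(z)|\ge L(|\mathcal B|-1)+1\ge Lp^{d/2}/8 . \tag{5.5}$$

We count the $z$ satisfying (5.5). There are at most $p+2$ choices of $\mathcal Z$. Choose $z_1,\dots,z_k$ in order, and let $\mathcal C_u$ be the set of $t\in\mathcal Z$ with $\|\langle z_j,t\rangle/p\|\le1/100$ for all $j\le u$, where $\mathcal C_0=\mathcal Z$.

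There are at most $20\log p$ steps with $|\mathcal C_u|<0.9|\mathcal C_{u-1}|$, and at each of them $z_u$ has at most $p^2$ possible values. At every other step,
$$\Big|\frac1{|\mathcal C_{u-1}|}\sum_{t\in\mathcal C_{u-1}}\mathrm e(\langle z_u,t\rangle)\Big|\ge\frac12 .$$
By Parseval's identity and (5.5), this leaves at most $4p^d/|\mathcal C_{u-1}|\le32p/L$ values of $z_u$. There are at most $2^k$ ways to say which steps are of which kind. The total number of such $z$ is thus at most
$$(p+2)\,p^{40\log p}\,(64p/L)^k .$$

Using $\Theta\le1$ and (5.1), their contribution to the expectation of (5.3) is at most
$$p^{3+40\log p}\cdot2\,(64/\sqrt L)^k .$$
This is $o(1)$, because $k\ge(\log n)^2$ while $\log p$ and $\log L$ are both of order $\log n$. ∎

## 6. Proof of Theorem 1.1

### 6.1. Roots modulo primes

Fix a smooth function $g\ge0$ supported in $[1,2]$ with integral one, and put $w(p)=g(p/P)\log p$. Let $r_f(p)$ be the number of distinct roots of $f$ in $\mathbb F_p$.

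**Lemma 6.1 (One root on average).** *Uniformly over monic irreducible $f\in\mathbb Z[t]$ of degree at most $n$ whose roots have modulus at most $2mn$,*
$$\sum_pw(p)\,r_f(p)=(1+o(1))P .$$

*Proof.* Let $\mathbb K=\mathbb Q[t]/(f)$, with discriminant $\Delta_{\mathbb K}$. Then $\log|\Delta_{\mathbb K}|\le\log|\operatorname{disc}f|\le n^3$. We use the explicit formula and the standard zero count [19, Chapter 5]. The number of nontrivial zeros of $\zeta_{\mathbb K}$ with imaginary part in $[T,T+1]$ is $O(\log|\Delta_{\mathbb K}|+n\log(|T|+2))$. The Mellin transform of $g$ decays rapidly on vertical lines. So Theorem A gives
$$\sum_{\mathfrak p,\ j\ge1}g(\mathrm N\mathfrak p^{\,j}/P)\log\mathrm N\mathfrak p=P+O(n^3P^{31/32}).$$

The terms in which $\mathrm N\mathfrak p^{\,j}$ is not prime contribute $O(n\sqrt P\log P)$. For $p\nmid\operatorname{disc}f$, the prime ideals of norm $p$ correspond to the roots of $f$ modulo $p$. The primes dividing $\operatorname{disc}f$ contribute $O(n^5)$. All these errors are $o(P)$, since $P\ge n^{200}$. ∎

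### 6.2. There is only one generic factor

Call a monic irreducible factor $f$ of $\Phi_n$ *generic* if

- **(G1)** $f$ does not divide the characteristic polynomial of any induced subgraph with fewer than $K$ vertices;
- **(G2)** for every $U\in\mathcal S_h$, the multiplicity of $f$ in the characteristic polynomial of $G-([k_h]\cup U)$ is at most $\varepsilon_0k_h$.

The factor $F_n$ is generic, because proper induced subgraphs of a connected graph have strictly smaller spectral radius. Since $k_h>\zeta n/2$, every factor of degree greater than
$$D=\max\{K,\ 2/(\varepsilon_0\zeta)\}$$
is also generic. The first assertion of Theorem 1.1 therefore follows from the next proposition.

**Proposition 6.2 (Uniqueness).** *Whp $F_n$ is the only generic factor of $\Phi_n$.*

*Proof.* Let $\mathcal N\ge1$ be the number of distinct generic factors, and let $f$ be one of them. Consider $\Phi_n$ and the characteristic polynomials that appear in (G1) and (G2). Remove all factors $f$ from each of them, and take the resultant of what remains with $f$. Call $p$ *exceptional for $f$* if it divides one of these nonzero integers or divides $\operatorname{disc}f$.

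There are at most $n^K+2n+2$ such integers, each of absolute value at most $e^{n^3}$. So there are at most $n^{K+4}$ exceptional primes, and their contribution to the sum in Lemma 6.1 is $o(P)$.

Let $p$ be non-exceptional, and let $\lambda$ be a root of $f$ modulo $p$. Then $\lambda$ is a root of no other irreducible factor of $\Phi_n$. Its multiplicity as a root of each polynomial in (G1) and (G2) equals the multiplicity of $f$ in that polynomial. Hence $(p,\lambda)$ is admissible.

Let $\Omega'$ be the event that $\mathcal E(p,\lambda)$ occurs for all admissible pairs. It holds whp. By Lemma 6.1,
$$(1-o(1))P\,\mathcal N\,\mathbf 1_{\Omega'}\le\sum_pw(p)\sum_{\lambda\in\mathbb F_p}\mathbf 1\{\det(A-\lambda)=0,\ \mathcal E(p,\lambda)\}.$$
By Proposition 5.1, the right side has expectation at most $(1+o(1))\sum_pw(p)=(1+o(1))P$. So $\mathbb E[\mathcal N\mathbf 1_{\Omega'}]\le1+o(1)$. Since $\mathcal N\ge1$ and $\Omega'$ holds whp, we conclude that $\mathcal N=1$ whp. ∎

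### 6.3. The degree of the giant factor

Let $\mathcal A_\rho$ be the finite set of algebraic integers of degree at most $D$ whose conjugates all lie in $[-\rho,\rho]$. Whp, every root of $Q_n$ outside $\mathcal A_\rho$ has a conjugate outside $[-\rho,\rho]$. Counted with multiplicity, the number of such roots is therefore at most $D$ times the number of eigenvalues outside $[-\rho,\rho]$.

On the other hand, $F_n$ has at most $D$ roots in $\mathcal A_\rho$. Each $\lambda\in\mathcal A_\rho$ has multiplicity $(\mu(\{\lambda\})+o_{\mathbb P}(1))n$. Letting $n\to\infty$ and then $\rho\to\infty$ gives
$$\frac{\deg Q_n}n\xrightarrow{\ \mathbb P\ }\mu\Big(\bigcup_\rho\mathcal A_\rho\Big).$$

Every atom of $\mu$ is whp a repeated eigenvalue, so it is a root of $Q_n$ and lies in this countable union. The limit is thus $1-\mu_c$.

Finally, Bordenave, Sen and Virág [5] show that the expected spectral measure of a unimodular tree with at least two ends has a nontrivial continuous part. The Pólya point tree has infinitely many ends, because every vertex has $m\ge2$ older neighbours. Hence $\mu_c>0$. ∎

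## 7. Proof of Theorem 1.2

We show that for large $m$, whp every factor is generic. Proposition 6.2 then gives $\Phi_n=F_n$.

Let $\chi\in[\chi_0,1-\chi_0]$. For large $m$ we have $m+\delta\ge5$, $\beta=2$ and $K=1$, so (G1) is vacuous. The constants $\alpha$, $C_0$, $\varepsilon$ and $\varepsilon_0$ are bounded above and below in terms of $\chi_0$ alone. It remains to check (G2).

### 7.1. Multiplicities in locally tree-like graphs

For a vertex set $S$, let $e(S)$ be the number of edges inside $S$, and let $\partial S$ be the set of vertices outside $S$ with a neighbour in $S$. We use the following result for trees of bounded degree.

**Theorem B (Salez [25]).** *Let $(\mathcal T,o)$ be a unimodular random tree of bounded degree with expected spectral measure $\mu_{\mathcal T}$, and let $\lambda\in\mathbb R$. Let $S$ be the set of vertices whose spectral measure has an atom at $\lambda$. Then*
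$$\mu_{\mathcal T}(\{\lambda\})=\mathbb P(o\in S)-\tfrac12\mathbb E\big[\deg_S(o)\mathbf 1\{o\in S\}\big]-\mathbb P(o\in\partial S).$$

**Lemma 7.1 (A bound on multiplicities).** *Fix $\eta>0$. Whp, for every induced subgraph $H$ of $G$ and every real $\lambda$, the multiplicity of $\lambda$ in $H$ is at most*
$$\eta n+\max_{S\subseteq V(H)}\big(|S|-e(S)-|\partial_HS|\big).$$

*Proof.* By passing to almost surely convergent subsequences, we may suppose that $(G_n)$ is deterministic and converges locally to a tree. Suppose that $(H_n,\lambda_n)$ violates the bound along a subsequence.

Choose $\Delta$ so that at most $\eta n/4$ vertices have degree above $\Delta$, and delete these vertices from $H_n$. This changes the multiplicity, and the size of any boundary, by at most $\eta n/4$. So the new graphs violate the bound with $\eta/2$ in place of $\eta$. They have at least $\eta n/2$ vertices, bounded degrees, and $o(n)$ cycles of each fixed length.

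Along a further subsequence, they converge locally to a unimodular tree $\mathcal T$, and $\lambda_n\to\lambda$. By weak convergence of the spectral measures, the upper limit of the normalised multiplicity of $\lambda_n$ is at most $\mu_{\mathcal T}(\{\lambda\})$.

Approximate the event $\{o\in S\}$ of Theorem B by an event that depends on a ball of fixed radius. This event defines vertex sets in the finite graphs. Since degrees are bounded, their normalised values of $|S|-e(S)-|\partial S|$ come arbitrarily close to $\mu_{\mathcal T}(\{\lambda\})$. This is a contradiction. ∎

Write $k=k_h$ and $X=X_{h-1}$. Suppose that (G2) fails for some factor and some $H=G-([k]\cup U)$. By Lemma 7.1, whp there is then a set $S\subseteq V(H)$ with
$$|S|-e(S)-|\partial_HS|\ge\varepsilon_0k/2 .$$
Let $T$ be the set of vertices in $S$ with no out-edge into $S$. Then $T$ is independent and $|T|\ge|S|-e(S)$. All out-edges of $T$ end in $\partial_HS\cup X$. The next lemma rules this out, and so completes the proof of Theorem 1.2.

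### 7.2. Independent sets expand

**Lemma 7.2 (Expansion).** *If $m\ge m_0(\chi_0)$, then whp there is no independent set $T$ of size $t\ge\varepsilon_0k/2$ whose out-edges have at most $t$ targets outside $X$.*

*Proof.* Let $a$ be a large integer depending only on $\chi_0$.

*Old vertices.* Consider $T\subseteq[N]$ with $|T|\ge N/(2a)$, where $N$ is of order $n$. By (2.2), each out-edge from the younger half of $T$ ends in $T$ with probability at least $C_0^{-1}(5a)^{-2}$. For large $m$, the set $T$ is therefore independent with probability at most $4^{-N}$. A union bound shows that whp no such set is independent.

Hence a set $T$ as in the lemma has $at<n$, and at least $t/2$ of its vertices lie outside $[at]$. We keep only these vertices, and we ignore their first out-edges.

*Pruning.* Call an out-edge of the current set *private* if its target is outside $X$ and is not the target of another of its out-edges. Repeatedly delete a vertex that has at least three private edges. Each deletion removes at least three targets, so there are at most $t/3$ deletions.

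We obtain a set $T'\subseteq[n]\setminus[at]$ of size $s\ge t/6$. It has at most $t$ targets outside $X$, and each of its vertices has at least $m-3$ non-private edges.

*The probability for a fixed $T'$.* Condition on $\mathcal G_{h-1}$. Reveal the out-edges of $T'$ in increasing order of their source, and stop if more than $t$ targets outside $X$ appear. Call an edge a *repeat* if it ends in $X$ or at an earlier target.

The set $[k]$ and the earlier targets together have at most $(1+2/\varepsilon_0)t$ elements. The blocks lie above $n/2$, and by (3.1) they have at most $t^+\le\sqrt{tn}$ elements. By (2.2), an edge from $v$ is a repeat with conditional probability at most $C_1(t/v)^{\alpha/2}$, where $C_1$ depends only on $\chi_0$. For $v>at$ and large $a$, this is at most
$$q_v=\tfrac1{64}(t/v)^{\alpha/4}.$$

A non-private edge that is not a repeat shares its target with a later repeat. This assignment is injective, and $q_v$ is decreasing in $v$. So the product of the bounds $q_v$ over the repeats is at most $\prod_{v\in T'}q_v^{(m-3)/2}$. There are at most $2^{ms}$ possible sets of repeats.

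*The union bound.* For large $m$,
$$\sum_{v>at}2^mq_v^{(m-3)/2}\le2^{9-2m}\sum_{v>at}(t/v)^2\le2^{9-2m}t .$$
Summing over all $T'$ of size $s$ gives at most
$$\frac{(2^{9-2m}t)^s}{s!}\le(6e\,2^{9-2m})^s\le2^{-s}.$$
Since $s\ge\varepsilon_0k/12$ is of order $n$, the sum over $s$ and $t$ is $o(1)$. ∎

## 8. Proof of Corollary 1.3

(a) The roots of $F_n$ are simple eigenvalues, so every repeated eigenvalue is a root of $Q_n$. This proves the first claim.

The Perron eigenvector can be chosen with entries in the field generated by its eigenvalue, and none of its entries is zero. Its Galois conjugates are eigenvectors for the other roots of $F_n$, and they also have no zero entry.

The dimension of the space reachable from $e_v$ is the number of eigenspaces that are not orthogonal to $e_v$. It is at least $\deg F_n$, and it exceeds $\deg F_n$ by at most the number of distinct roots of $Q_n$. By Section 6.3, the latter is $o_{\mathbb P}(n)$.

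(b) An irreducible polynomial of degree $n\ge2$ has distinct nonzero roots. If a rational vector $w$ is orthogonal to one eigenvector, then by conjugation it is orthogonal to all of them, so $w=0$. This gives both the linear independence and the controllability. ∎
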